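\documentclass{amsart}

\usepackage{amssymb}
\usepackage{times,fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{construction}[subsection]{Construction}
\newtheorem{notation}[subsection]{Notation}
\newtheorem*{conventions*}{Conventions}
\newtheorem{remark}[subsection]{Remark}

\numberwithin{equation}{subsection}
\newcommand{\colim}{\mathop{\mathrm{colim}}}
\newcommand{\Tot}{\mathop{\mathrm{Tot}}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Spf}{\mathrm{Spf}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\tube}[2]{{]#1[}_{#2}}

\begin{document}

\title{Rigid cohomology and singular lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
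We show that the \v{C}ech--Alexander complex of any flat lift of a variety in characteristic $p$, however singular, computes its rigid cohomology, and that isocrystals can be described on any such lift. As an application, we prove a specialisation theorem for the fundamental group of convergent isocrystals along arbitrary reduced degenerations. A parallel argument identifies the stratifying and infinitesimal cohomology of singular schemes, as conjectured by Grothendieck.
\end{abstract}

\maketitle

\noindent
Berthelot's comparison theorem \cite[Theorem V.2.3.2]{Berthelot} says that the de Rham cohomology of a smooth proper $\mathbf{Z}_p$-scheme depends only on its special fibre. This fails for singular fibres: a nodal cubic can be lifted either to a nodal cubic or to an elliptic curve, and the two have different Betti numbers. For this reason, the rigid cohomology of a singular variety $X$ is defined by embedding $X$ into a smooth formal scheme \cite{BerthelotFinitude, LeStum}, and lifts of $X$ itself play no role. Isocrystals are handled in the same way. Smoothness of the ambient space is used twice in these constructions: to extend maps to thickenings, and to prove the Poincar\'e lemma.

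\medskip\noindent
Bhatt and de Jong \cite{BdJ} derived Berthelot's theorem from a study of the \v{C}ech--Alexander complex. We show here that, once it is phrased in terms of this complex, the theorem holds rationally with no smoothness hypothesis. Every flat lift computes rigid cohomology, and also the category of overconvergent isocrystals; see Theorem \ref{theorem-main}. We deduce an analogue for isocrystals of Grothendieck's specialisation theorem \cite[Expos\'e X]{SGA1}: in a flat projective family with geometrically reduced special fibre, the fundamental group classifying flat bundles on the generic fibre surjects onto the one classifying convergent isocrystals on the special fibre (Theorem \ref{theorem-specialisation}). Finally, Theorem \ref{theorem-infinitesimal} treats the infinitesimal site over any noetherian base. It contains the comparison of stratifying and infinitesimal cohomology for singular schemes proposed in \cite[Conjecture 4.2]{Crystals}.

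\medskip\noindent
For smooth ambient spaces these descriptions are due to Grothendieck \cite{Crystals}, Berthelot \cite{BerthelotFinitude} and Ogus \cite{Ogus}. The device of comparing two embeddings through their product is theirs, and the proof of Lemma \ref{lemma-smooth} is taken from \cite{BdJ}. Regarding a tube as a cover of a quotient is the point of view of the de Rham stacks of \cite{GR, ABLRS, Qin}. We know no reference for the three theorems, but the methods are elementary, and in characteristic zero Theorem \ref{theorem-infinitesimal} should also follow from \cite{GR}. The results fall short of what one would most like to have, namely a finitely generated {\em integral} theory for singular varieties in every characteristic (see \cite{ESS} for this problem). We do not construct one, and Example \ref{example-integral} shows that the integral version of Theorem \ref{theorem-main} is false.

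\begin{conventions*}
We fix a complete discrete valuation ring $V$ with uniformiser $\pi$, residue field $k$ of characteristic $p$, and fraction field $K$ of characteristic $0$. In \S\S\ref{section-review}--\ref{section-specialisation}, all $k$-schemes and all ($\pi$-adic) formal $V$-schemes are separated and of finite type. Rigid spaces are adic spaces locally of finite type over $K$, as in \cite{Huber}. For a nonarchimedean field $C$, we write $\cO_C$, $\mathfrak{m}_C$ and $k_C$ for its ring of integers, maximal ideal and residue field. A module on a simplicial or bisimplicial ringed space is {\em cartesian} if all its pullback maps are isomorphisms.
\end{conventions*}

\section{Review of tubes and isocrystals}
\label{section-review}

\noindent
Fix an open immersion $X \subset \Xb$ of $k$-schemes. An {\em embedding} is a closed immersion of $\Xb$ into a formal $V$-scheme $Q$. We call it flat or smooth if $Q$ is flat or smooth over $V$. A product of embeddings is an embedding via the diagonal.

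\medskip\noindent
The {\em tube} $\tube{\Xb}{Q}$ is the open subspace of the generic fibre $Q_K$ on which the local equations of $\Xb$ are topologically nilpotent. Thus a $(C,C^+)$-point of $Q_K$ lies in the tube if and only if the induced $k_C$-point of $Q$ lies in $\Xb$. A point of $(Q \times Y)_K$ therefore lies in $\tube{\Xb}{Q \times Y}$ if and only if its two components reduce to the same element of $\Xb(k_C)$. This gives
\begin{equation}
\label{equation-nerve}
\tube{\Xb}{Q \times Y \times Y'} = \tube{\Xb}{Q \times Y} \times_{\tube{\Xb}{Q}} \tube{\Xb}{Q \times Y'}.
\end{equation}

\medskip\noindent
For a rigid space $Z$ over $\tube{\Xb}{Q}$, let $Z^\dagger \subset Z$ be the complement of the preimage of $\tube{\Xb - X}{Q}$. This is a closed subset, and we equip it with the restriction $\cO^\dagger$ of $\cO_Z$. We abbreviate
$$
T(Q) := (\tube{\Xb}{Q})^\dagger.
$$
Berthelot's functor $j^\dagger$ is restriction to $T(Q)$ followed by pushforward, so his coherent $j^\dagger\cO$-modules are the finitely presented $\cO^\dagger$-modules. If $X = \Xb$, then $T(Q)$ is the whole tube.

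\medskip\noindent
An {\em isocrystal} $E$ on $(X,\Xb)$ means a finitely presented overconvergent isocrystal in the sense of \cite[Chapter 7]{LeStum}. It has a realisation $E_Q$ on $T(Q)$ for every embedding $Q$, compatibly with pullback. When $X = \Xb$, these are the convergent isocrystals. We use the following facts about a {\em smooth} embedding $P$.
\begin{enumerate}
\item Realisation is an equivalence between isocrystals on $(X,\Xb)$ and cartesian finitely presented $\cO^\dagger$-modules on $T(P^{\bullet+1})$; see \cite[\S\S 7.1--7.2]{LeStum}.
\item If $P' \to P$ is a smooth map of smooth embeddings, then
$$
R\Gamma(T(P), E_P \otimes \Omega^*) \longrightarrow R\Gamma(T(P'), E_{P'} \otimes \Omega^*)
$$
is a quasi-isomorphism; see \cite[Theorem 6.5.2]{LeStum}.
\end{enumerate}
The complex in (2) is denoted $R\Gamma_{rig}((X,\Xb)/K, E)$. For $\Xb$ proper, it is the rigid cohomology of $X$ with coefficients in $E$.

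\section{The comparison for flat lifts}
\label{section-comparison}

\noindent
We now replace the smooth embedding $P$ by a flat one. The case to keep in mind is that of a flat lift, where $\Xb$ is the entire special fibre.

\begin{notation}
\label{notation-cech}
For an embedding $Y$ and an isocrystal $E$, the {\em \v{C}ech--Alexander complex} is
$$
\check{C}(Y,E) := \Tot \Big( R\Gamma(T(Y), E_Y) \to R\Gamma(T(Y^2), E_{Y^2}) \to R\Gamma(T(Y^3), E_{Y^3}) \to \cdots \Big).
$$
Let $\mathrm{Desc}(Y)$ be the category of cartesian finitely presented $\cO^\dagger$-modules on $T(Y^{\bullet+1})$. An object is a module $M$ on $T(Y)$ with an isomorphism $\epsilon : \mathrm{pr}_2^* M \to \mathrm{pr}_1^* M$ on $T(Y^2)$ that satisfies the cocycle condition on $T(Y^3)$.
\end{notation}

\subsection{Local sections of tubes}
If $Y$ is smooth, then $\tube{\Xb}{Q \times Y} \to \tube{\Xb}{Q}$ is a fibration in open polydiscs. For general $Y$ its fibres are the Milnor fibres of $Y$, which can have plenty of cohomology. For a \v{C}ech complex, however, all that matters is the existence of local sections.

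\begin{lemma}
\label{lemma-sections}
Let $Q$ be an embedding and $Y$ a flat embedding. Then $\tube{\Xb}{Q \times Y} \to \tube{\Xb}{Q}$ has sections locally for the \'etale topology on the target.
\end{lemma}

\begin{proof}
Put $Z = \tube{\Xb}{Q}$, and let $W$ be the smooth locus of $(Y_K)_{red}$. As $K$ has characteristic $0$, the complement of $W$ in $Y_K$ is Zariski closed and nowhere dense, and it remains so after extension of the ground field.

Fix $z \in Z$. Let $C$ be a completed algebraic closure of the residue field $k(z)$, and choose $C^+$ so that $z$ is the image of the closed point of $\mathrm{Spa}(C,C^+)$. By the definition of the tube, the resulting map $\Spf(C^+) \to Q$ induces a map
$$
x : \Spec(C^+/\mathfrak{m}_C) \longrightarrow \Xb.
$$
Its source is local, so it lands in an affine open $\Spf(B) \subset Y$.

We first lift $x$ to $W$. The $\cO_C$-algebra $B \otimes^\wedge_V \cO_C$ is flat, so its specialisation map is surjective on closed points \cite[\S 8.3]{Bosch}. Hence the maps $B \to \cO_C$ lifting $B \xrightarrow{x} C^+/\mathfrak{m}_C \subset k_C$ are the $C$-points of a {\em non-empty} open subspace of $Y_C$. One of them, say $y$, lies in $W$. We have $y(B) \subset C^+$, because this holds modulo $\mathfrak{m}_C$ and $\mathfrak{m}_C \subset C^+$. Thus $(z,y)$ is a $(C,C^+)$-point of
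$$
U := (Z \times W) \cap \tube{\Xb}{Q \times Y}.
$$

The space $U$ is open in $Z \times W$, hence smooth over $Z$. After shrinking $U$ around our point, there is an \'etale $Z$-map $U \to Z \times \mathbf{B}^r$ to a relative closed unit ball \cite[Corollary 1.6.10]{Huber}. Let $t \in (C^+)^r$ be the coordinates of our point. The image of $U$ is open, so it contains a rational neighbourhood of $(z,t)$. The finitely many inequalities $|f_i| \leq |g| \neq 0$ defining this neighbourhood also hold at $(z,t')$ for all $t'$ sufficiently close to $t$.

The algebraic closure of $k(z)$ is dense in $C$, so we may take $t' \in (C^+)^r$ algebraic over $k(z)$. Then $t'$ comes from an $r$-tuple of sections of $\cO^+$ on an \'etale neighbourhood $Z'$ of the geometric point $z$, that is, from a $Z$-map $Z' \to Z \times \mathbf{B}^r$. The space $Z' \times_{Z \times \mathbf{B}^r} U$ is \'etale over $Z$, its image contains $z$, and it maps to $\tube{\Xb}{Q \times Y}$ over $Z$.
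\end{proof}

\noindent
To use these sections, we need \'etale descent in the presence of overconvergence conditions.

\begin{lemma}
\label{lemma-etale}
Let $Q$ be an embedding. On the category of rigid spaces $Z$ over $\tube{\Xb}{Q}$, the finitely presented $\cO^\dagger$-modules on $Z^\dagger$ form a stack for the \'etale topology. If $M$ is such a module on $T(Q)$, then $Z \mapsto R\Gamma(Z^\dagger, M)$ satisfies \'etale descent.
\end{lemma}

\begin{proof}
Descent for open covers is clear. We may therefore restrict attention to a surjective \'etale map $Z_0 \to Z$ of affinoids, where $Z$ lies over an affine open of $Q$ on which $\Xb - X$ is cut out in $\Xb$ by functions $g_1, \dots, g_r$. Let $Z_\bullet$ be the \v{C}ech nerve of $Z_0 \to Z$. For $\lambda < 1$ in $|K^\times|^{\mathbf{Q}}$, let $Z^\lambda \subset Z$ be the quasi-compact open subset where $\max_i |g_i| \geq \lambda$, and define $Z_n^\lambda$ likewise. Then $Z^\dagger = \bigcap_\lambda Z^\lambda$ and $Z_n^\dagger = \bigcap_\lambda Z_n^\lambda$.

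These are cofiltered intersections of quasi-compact opens in spectral spaces. Hence the category of finitely presented modules on $Z_n^\dagger$ is the filtered colimit of the categories of coherent modules on the $Z_n^\lambda$, and
$$
R\Gamma(Z_n^\dagger, M) = \colim_{\lambda} R\Gamma(Z_n^\lambda, M).
$$
The same holds for $Z$. Coherent modules and their cohomology descend along the \'etale covers $Z_0^\lambda \to Z^\lambda$ by \cite[\S 3.2]{dJvdP}. Both statements pass to the colimit: a descent datum involves only $Z_0$, $Z_1$ and $Z_2$, and filtered colimits commute with totalisations of complexes concentrated in non-negative degrees.
\end{proof}

\begin{corollary}
\label{corollary-two-flat}
Let $Y$ and $Y'$ be flat embeddings, and let $E$ be an isocrystal. Then the maps
$$
\check{C}(Y,E) \longrightarrow \Tot_{m,n} R\Gamma\big(T(Y^{m+1} \times Y'^{\,n+1}), E\big) \longleftarrow \check{C}(Y',E)
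$$
are quasi-isomorphisms. Moreover, pullback identifies both $\mathrm{Desc}(Y)$ and $\mathrm{Desc}(Y')$ with the category of cartesian finitely presented modules on $T(Y^{\bullet+1} \times Y'^{\,\bullet+1})$.
\end{corollary}

\begin{proof}
Fix $m$ and put $Q = Y^{m+1}$. By \eqref{equation-nerve}, the simplicial space $\tube{\Xb}{Q \times Y'^{\,\bullet+1}}$ is the \v{C}ech nerve of $\tube{\Xb}{Q \times Y'} \to \tube{\Xb}{Q}$. This map generates a covering sieve for the \'etale topology by Lemma \ref{lemma-sections}. Lemma \ref{lemma-etale} then gives descent along it, both for modules and for cohomology. Taking the limit over $m$ proves the assertions about $Y$, and those about $Y'$ follow by symmetry.
\end{proof}

\subsection{The main theorem}
Corollary \ref{corollary-two-flat} shows that all flat embeddings give the same answer. We now identify that answer.

\begin{theorem}
\label{theorem-main}
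Assume that $\Xb$ has a smooth embedding, as it does if it is affine or projective. Let $Y$ be any flat embedding.
\begin{enumerate}
\item The functor $E \mapsto E_{Y^{\bullet+1}}$ is an equivalence between isocrystals on $(X,\Xb)$ and $\mathrm{Desc}(Y)$.
\item For every isocrystal $E$ there is a canonical quasi-isomorphism
$$
R\Gamma_{rig}((X,\Xb)/K, E) \simeq \check{C}(Y,E).
$$
\end{enumerate}
\end{theorem}

\noindent
For smooth embeddings, part (2) is well known. We recall a proof along the lines of \cite[Theorem 2.12]{BdJ}.

\begin{lemma}
\label{lemma-smooth}
For a smooth embedding $P$, the two projections
$$
R\Gamma(T(P), E \otimes \Omega^*) \longleftarrow \Tot_n R\Gamma(T(P^{n+1}), E \otimes \Omega^*) \longrightarrow \check{C}(P,E)
$$
are quasi-isomorphisms.
\end{lemma}

\begin{proof}
By fact (2) of \S\ref{section-review}, all coface maps of the cosimplicial complex in the middle are quasi-isomorphisms. Hence so is the left arrow.

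For the right arrow, it suffices to show that $\Tot_n R\Gamma(T(P^{n+1}), E \otimes \Omega^i)$ is acyclic for each $i > 0$. By the Mayer--Vietoris sequence, we may assume that $P$ has \'etale coordinates $x_1, \dots, x_d$. Then $\Omega^1 = \cO^\dagger \otimes_K L^n$ on $T(P^{n+1})$, where $L^n$ has as a basis the forms $\mathrm{pr}_e^* \mathrm{d}x_a$ for $0 \leq e \leq n$ and $1 \leq a \leq d$. The cosimplicial vector space $L^\bullet$ is homotopy equivalent to zero \cite[Example 2.16]{BdJ}. The same is therefore true, for each $q$, of
$$
H^q(T(P^{\bullet+1}), E \otimes \Omega^i) = H^q(T(P^{\bullet+1}), E) \otimes_K \wedge^i L^\bullet.
$$
Thus the spectral sequence of the totalisation has vanishing $E_2$-page.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-main}]
Choose a smooth embedding $P$, and apply Corollary \ref{corollary-two-flat} to $Y$ and $P$. The resulting equivalence $\mathrm{Desc}(Y) \simeq \mathrm{Desc}(P)$ commutes with the realisation functors, so (1) follows from fact (1) of \S\ref{section-review}. The resulting quasi-isomorphism $\check{C}(Y,E) \simeq \check{C}(P,E)$, combined with Lemma \ref{lemma-smooth}, gives (2). All maps used are functorial in $P$. Comparing $P$ and $P'$ with $P \times P'$ therefore shows that the result does not depend on $P$.
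\end{proof}

\noindent
Here is the resulting form of Berthelot's theorem for singular lifts.

\begin{corollary}
\label{corollary-lift}
Let $\mathcal{Y}$ be a flat projective $V$-scheme with special fibre $X$ and formal completion $Y$. Then the totalisation of
$$
R\Gamma(\mathcal{Y}_K, \cO) \to R\Gamma(\tube{X}{Y^2}, \cO) \to R\Gamma(\tube{X}{Y^3}, \cO) \to \cdots
$$
computes $R\Gamma_{rig}(X/K)$. In particular, it depends only on $X$.
\end{corollary}

\begin{proof}
Take $X = \Xb$ in Theorem \ref{theorem-main}. We have $\tube{X}{Y} = \mathcal{Y}_K^{an}$, and GAGA identifies the first term.
\end{proof}

\begin{remark}
Flatness is the right hypothesis. For an arbitrary embedding $Y$, let $Y^{fl} \subset Y$ be defined by the ideal of $\pi$-power torsion. The tubes of $\Xb$ in the powers of $Y$ are the tubes of $\Xb \cap Y^{fl}$ in the powers of $Y^{fl}$. Hence $\check{C}(Y,E)$ always computes the cohomology of the pair $(X \cap Y^{fl}, \Xb \cap Y^{fl})$.
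\end{remark}

\section{Specialisation of the fundamental group}
\label{section-specialisation}

\noindent
Theorem \ref{theorem-main} describes an isocrystal by a module on a lift together with an isomorphism $\epsilon$ on the tube of the diagonal. In this section we show that, when the special fibre is reduced, one loses nothing by remembering only the Taylor expansion of $\epsilon$.

\begin{construction}
\label{construction-taylor}
A {\em stratification} on a coherent module $M$, on a scheme or a rigid space, is a compatible system of isomorphisms $\mathrm{pr}_2^*M \simeq \mathrm{pr}_1^*M$ on the infinitesimal neighbourhoods of the diagonal which satisfies the cocycle condition. On a smooth space over $K$ this is the same as an integrable connection. Stratifications pull back along arbitrary morphisms, and we call a map {\em horizontal} if it respects them.

Let $X = \Xb$, and let $E$ be a convergent isocrystal on $X$. For any embedding $Q$, the space $\tube{X}{Q^2}$ is an open neighbourhood of the diagonal in $\tube{X}{Q} \times \tube{X}{Q}$. Hence $E_Q$ carries a stratification, and the pullback isomorphisms between realisations are horizontal. In the situation of Corollary \ref{corollary-lift}, GAGA turns $E_Y$ into a stratified coherent module on $\mathcal{Y}_K$. We obtain a tensor functor
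$$
\mathrm{sp}^* : \mathrm{Isoc}(X/K) \longrightarrow \mathrm{Strat}(\mathcal{Y}_K/K)
$$
from convergent isocrystals to stratified coherent modules.
\end{construction}

\begin{theorem}
\label{theorem-specialisation}
Let $\mathcal{Y}$ be a flat projective $V$-scheme whose special fibre $X$ is geometrically reduced. Then $\mathrm{sp}^*$ is fully faithful, and its essential image is stable under subobjects. Consequently, if $X$ is connected and $y \in \mathcal{Y}(V)$, then the homomorphism of Tannakian fundamental groups
$$
\pi_1^{strat}(\mathcal{Y}_K, y_K) \longrightarrow \pi_1^{conv}(X, y_k)
$$
is faithfully flat.
\end{theorem}

\noindent
The proof needs two standard facts, whose short proofs we include.

\begin{lemma}
\label{lemma-horizontal}
A stratified coherent module on a rigid space $Z$ is locally free. A horizontal map of such modules which is zero on the fibre at a classical point $z$ is zero on the connected component of $z$.
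\end{lemma}

\begin{proof}
To study a neighbourhood of a classical point $z$, we may extend $K$ and assume that $z$ is rational. Restricting the stratification to $\{z\} \times Z$ gives compatible isomorphisms
$$
M/\mathfrak{m}_z^n M \simeq M(z) \otimes_K \cO_{Z,z}/\mathfrak{m}_z^n,
$$
functorial for horizontal maps. Thus $M$ is free near $z$, and a horizontal map vanishing at $z$ vanishes near $z$. The ideal generated by the matrix entries of a horizontal map therefore has stalk $0$ or $\cO_{Z,z}$ at every classical point, so it defines an open and closed subspace.
\end{proof}

\begin{lemma}
\label{lemma-connected}
Let $Q$ be a flat formal $V$-scheme with reduced special fibre, and let $x \in Q$ be a closed point. Then $\tube{x}{Q}$ is non-empty and connected.
\end{lemma}

\begin{proof}
The tube is the generic fibre of $\Spf(R)$, where $R$ is the completed local ring of $Q$ at $x$. By \cite[Lemma 7.1.9]{deJong}, its classical points are the maximal ideals of $R[1/\pi]$, with the same completed local rings. In particular it is non-empty. By excellence $R/\pi$ is reduced. Hence $R$ is reduced, and its normalisation $R'$ is finite over $R$.

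Let $e$ be an idempotent function on the tube. The power-bounded functions on the generic fibre of $\Spf(R')$ are the elements of $R'$ \cite[Proposition 7.3.6]{deJong}, so $e$ pulls back to an idempotent $e' \in R'$. The image of $e'$ in $(R'/R)[1/\pi]$ vanishes after completion at each maximal ideal of $R[1/\pi]$, so $e' \in R[1/\pi]$. Let $m \geq 0$ be minimal with $f = \pi^m e' \in R$. If $m > 0$, then $f^2 = \pi^m f \in \pi R$, so $f \in \pi R$, which contradicts minimality. Thus $e'$ is an idempotent of the local ring $R$, and $e$ is $0$ or $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-specialisation}]
We first claim that every connected component of $\tube{X}{Y^2}$ meets the diagonal. A component contains a classical point, which lies in $\tube{x}{Y^2}$ for some closed point $x \in X$. The special fibre $X \times_k X$ of $Y^2$ is reduced, so $\tube{x}{Y^2}$ is connected by Lemma \ref{lemma-connected}. It contains the diagonal copy of $\tube{x}{Y}$, which is non-empty by the same lemma. This proves the claim. By Lemma \ref{lemma-horizontal}, a horizontal map on $\tube{X}{Y^2}$ which vanishes on the diagonal is therefore zero.

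Let $E$ and $E'$ be convergent isocrystals, with descent data $\epsilon$ and $\epsilon'$ on $\tube{X}{Y^2}$. These are horizontal, and they restrict to the identity on the diagonal. If $\varphi : E_Y \to E'_Y$ is horizontal, then
$$
\epsilon' \circ \mathrm{pr}_2^*\varphi - \mathrm{pr}_1^*\varphi \circ \epsilon
$$
is horizontal and vanishes on the diagonal, so it is zero. Thus $\varphi$ is a morphism in $\mathrm{Desc}(Y)$. By Theorem \ref{theorem-main}, it comes from a unique morphism $E \to E'$.

Next let $F \subset E_Y$ be a stratified submodule. It is a subbundle, since $E_Y/F$ is stratified and hence locally free. The map $\mathrm{pr}_2^*F \to \mathrm{pr}_1^*(E_Y/F)$ induced by $\epsilon$ is horizontal and vanishes on the diagonal, so it is zero. The same argument applies to $\epsilon^{-1}$. Hence $\epsilon$ restricts to a descent datum on $F$, and Theorem \ref{theorem-main} shows that $F$ comes from a subisocrystal of $E$.

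The last assertion now follows from \cite[Proposition 2.21]{DM}.
\end{proof}

\noindent
No condition on the singularities of $X$ is needed, so the theorem applies to all reduced members of a family whose general member is well understood.

\begin{corollary}
Let $X \subset \mathbf{P}^N_k$ be a geometrically reduced complete intersection of dimension at least $2$. Then every convergent isocrystal on $X$ is constant.
\end{corollary}

\begin{proof}
Any lift of the equations of $X$ defines a flat $V$-scheme $\mathcal{Y}$, and $\mathcal{Y}_K$ is smooth for a general lift. A bundle with integrable connection on $\mathcal{Y}_K$ is defined over a finitely generated field, which we may embed in $\mathbf{C}$. Smooth complex complete intersections of dimension at least $2$ are simply connected, so the bundle is constant. Now use the full faithfulness of $\mathrm{sp}^*$.
\end{proof}

\begin{remark}
Reducedness cannot be dropped from Theorem \ref{theorem-specialisation}. For $\mathcal{Y} = \Spec(V[x]/(x^2 - \pi))$, the unit object has endomorphism ring $K$ in $\mathrm{Isoc}(X/K)$ and $K(\sqrt{\pi})$ in $\mathrm{Strat}(\mathcal{Y}_K/K)$. Theorem \ref{theorem-main} does apply to this lift: the tube $\tube{X}{Y^2}$ has a second component, disjoint from the diagonal.
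\end{remark}

\section{Infinitesimal analogues}
\label{section-infinitesimal}

\noindent
We now replace tubes by formal completions. Local sections no longer exist, since a singular scheme is not a retract of its thickenings. Their place is taken by a d\'evissage using flatness, which works over any base.

\begin{notation}
\label{notation-infinitesimal}
Let $S$ be a noetherian scheme and $X$ a separated $S$-scheme of finite type. In this section an {\em embedding} is a closed immersion of $X$ into a separated $S$-scheme $Q$ of finite type, and $Q^\wedge$ is the completion of $Q$ along $X$. Products and flatness are relative to $S$. A {\em crystal} is a crystal in finitely presented modules on the infinitesimal site $(X/S)_{inf}$. A crystal $E$ defines a coherent module $E(Q)$ on $Q^\wedge$, which we regard as a Zariski sheaf on $X$. We write $u$ for the projection from the infinitesimal topos to the Zariski topos of $X$.
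\end{notation}

\begin{lemma}
\label{lemma-formal-descent}
Let $Q$ and $Y$ be affine embeddings over an affine base $S$, with $Y$ flat. Put $A = \cO(Q^\wedge)$ and $A^n = \cO((Q \times Y^{n+1})^\wedge)$. Then $N \mapsto N \otimes_A A^\bullet$ is an equivalence between finite $A$-modules and cartesian cosimplicial $A^\bullet$-modules with finite terms. Moreover, $N \to N \otimes_A A^\bullet$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Let $I \subset A$ be the ideal of $X$. Each $A^n$ is noetherian and complete for an ideal containing $IA^n$, so finite $A^n$-modules are $I$-adically complete. The map $A \to A^0$ and the coface maps of $A^\bullet$ are completions of flat maps, so they are flat by the local criterion. The formal schemes $(X \times Y^{n+1})^\wedge$, whose rings of functions are the $A^n/IA^n$, form the \v{C}ech nerve of
$$
(X \times Y)^\wedge \longrightarrow X.
$$
This map has a section, namely the graph of $X \to Y$. As $I$ lies in the Jacobson radical of $A$, it follows that $A \to A^0$ is faithfully flat.

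Let $M^\bullet$ be a cartesian module with finite terms. We claim that
\begin{equation}
\label{equation-claim}
H^i(M^\bullet) = 0 \text{ for } i > 0, \qquad H^0(M^\bullet) \text{ is finite over } A, \qquad H^0(M^\bullet) \otimes_A A^\bullet \simeq M^\bullet.
\end{equation}
If $IM^\bullet = 0$, this is descent along a map with a section. In general, the modules $I^jM^\bullet/I^{j+1}M^\bullet$ are cartesian, because the coface maps are flat. By induction on $j$, the flatness of $A \to A^n$ and the five lemma, \eqref{equation-claim} holds for each $M^\bullet/I^jM^\bullet$.

Put $N_j = H^0(M^\bullet/I^jM^\bullet)$. The map $N_{j+1}/I^jN_{j+1} \to N_j$ becomes an isomorphism after tensoring with $A^0$, so it is an isomorphism. Hence $N = \lim_j N_j$ is a finite $A$-module with $N/I^jN = N_j$. The towers $\{M^n/I^jM^n\}_j$ and $\{N_j\}_j$ have surjective transition maps, so the cohomology of $M^\bullet = \lim_j M^\bullet/I^jM^\bullet$ is $N$, placed in degree $0$. The map $N \otimes_A A^n \to M^n$ is an isomorphism modulo every power of $I$, hence an isomorphism. This proves \eqref{equation-claim}.

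Finally, let $N$ be any finite $A$-module. By \eqref{equation-claim}, the map $N \to H^0(N \otimes_A A^\bullet)$ becomes an isomorphism after tensoring with $A^0$, so it is an isomorphism.
\end{proof}

\begin{theorem}
\label{theorem-infinitesimal}
In the situation of Notation \ref{notation-infinitesimal}, let $Y$ be a flat embedding. Then $E \mapsto E(Y^{\bullet+1})$ is an equivalence between crystals and cartesian coherent modules on $(Y^{\bullet+1})^\wedge$. For every crystal $E$, the natural map
$$
Ru_* E \longrightarrow \big( E(Y) \to E(Y^2) \to E(Y^3) \to \cdots \big)
$$
is a quasi-isomorphism.
\end{theorem}

\begin{proof}
The formal scheme $Y^\wedge$ defines an object of the infinitesimal topos, whose powers are the $(Y^{n+1})^\wedge$. Over an affine open of $X$, these objects have no higher cohomology with coefficients in $E$, by the Mittag-Leffler condition. Restriction to the simplicial object $(Y^{\bullet+1})^\wedge$ thus gives the map in the statement.

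Both assertions are local, so we may assume that $S$ and $Y$ are affine. Choose an embedding $P$ of $X$ into an affine space over $S$. Then $P^\wedge$ covers the final object of the topos, so the theorem holds for $P$; see \cite[\S\S 4--5]{Crystals}. Now apply Lemma \ref{lemma-formal-descent} to the rows and to the columns of $(P^{\bullet+1} \times Y^{\bullet+1})^\wedge$. It shows that
$$
E(P^{\bullet+1}) \longrightarrow \Tot E(P^{\bullet+1} \times Y^{\bullet+1}) \longleftarrow E(Y^{\bullet+1})
$$
are quasi-isomorphisms, and that the three corresponding categories of cartesian coherent modules are equivalent. These identifications are compatible with the maps from $Ru_*E$ and with the functors from crystals. Hence the theorem holds for $Y$.
\end{proof}

\noindent
The {\em stratifying site} $(X/S)_{strat}$ consists of the thickenings which locally admit a retraction to $X$. Taking $Y = X$ gives the following.

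\begin{corollary}
\label{corollary-stratifying}
Assume that $X$ is flat over $S$, for example that $S$ is the spectrum of a field. Then crystals on $X/S$ are equivalent to stratified coherent $\cO_X$-modules, and
$$
R\Gamma((X/S)_{inf}, E) \simeq R\Gamma((X/S)_{strat}, E)
$$
for every crystal $E$. In particular, if $S = \Spec(\mathbf{C})$, then $H^*((X/S)_{strat}, \cO) \simeq H^*(X(\mathbf{C}), \mathbf{C})$.
\end{corollary}

\begin{proof}
A stratified coherent module is a cartesian coherent module on $(X^{\bullet+1})^\wedge$. The object $X$ covers the final object of the stratifying topos, so the hypercohomology of $E(X^{\bullet+1})$ computes stratifying cohomology. Now apply Theorem \ref{theorem-infinitesimal}. Over $\mathbf{C}$, infinitesimal cohomology is the de Rham cohomology of formal neighbourhoods in smooth varieties (see \cite[Remark 3.7]{BdJ}), and this is singular cohomology by \cite[Chapter IV]{Hartshorne}.
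\end{proof}

\begin{remark}
In the situation of Corollary \ref{corollary-lift}, both fibres of $\mathcal{Y}$ now have their cohomology computed by functions on the powers of $\mathcal{Y}_K$. Functions on the tube of the diagonal compute the rigid cohomology of $X$. Functions on the formal neighbourhood of the diagonal compute Hartshorne's de Rham cohomology of $\mathcal{Y}_K$. Taylor expansion along the diagonal gives a map from the first to the second, and smoothness of $\mathcal{Y}$ enters Berthelot's theorem, after inverting $p$, only to make this map an isomorphism.
\end{remark}

\noindent
We end with two examples which mark the limits of these results.

\begin{example}
Flatness is needed in Corollary \ref{corollary-stratifying}. Let $S = \Spec(\mathbf{C}[t])$, and let $X$ be the origin. Every power of $X$ over $S$ equals $X$, so the stratifying cohomology of $\cO$ is $\mathbf{C}$. On the other hand, $S$ is a smooth embedding of $X$, so the infinitesimal cohomology is $\mathbf{C}[[t]]$.
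\end{example}

\begin{example}
\label{example-integral}
Theorem \ref{theorem-main} becomes false if rigid cohomology is replaced by crystalline cohomology and tubes by divided power envelopes. Let $B = \mathbf{Z}_p[x,y]/(x^2,xy,y^2)$, a flat lift of $X = \Spec(B/p)$. The divided power envelope of $X$ in $\Spec(B)$, compatible with the divided powers on $p$, is $\Spec(B)$ itself. Hence $H^0$ of the associated \v{C}ech--Alexander complex is a submodule of $B$, and so is torsion free. However, $H^0_{cris}(X/\mathbf{Z}_p)$ contains non-zero $p$-torsion by \cite[Appendix (A.2)]{BO}.
\end{example}

\end{document}
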